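# Finite-time curvature blow-up for two-dimensional gravity water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth periodic initial data for the two-dimensional gravity water wave equations, satisfying the strict Taylor sign condition, whose unique smooth solution develops a local singularity in finite time. The surface remains a uniformly $C^1$ graph away from the bottom, and the velocity remains bounded, while the curvature and the velocity gradient tend to infinity. This happens for irrotational flow over every non-flat analytic periodic bottom. It also happens over a flat bottom with nonzero constant vorticity, if the period is long enough. The singularity forms shortly after the flow loses the Taylor sign.

## 1. Introduction

Identify $\mathbb R^2$ with $\mathbb C$, and write $z\cdot z'=\operatorname{Re}\bar zz'$ and $z\times z'=\operatorname{Im}\bar zz'$. Everything is $2\pi$-periodic in $x$. The fluid lies between a fixed real-analytic bottom $\Sigma=\{y=b(x)\}$ and a free surface $\Gamma(t)$. It satisfies
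$$u_t+u\cdot\nabla u+\nabla p=-ig,\qquad \operatorname{div}u=0,\qquad \operatorname{curl}u=\omega, \tag{1}$$
where $g>0$ and $\omega$ are constants. The velocity is tangent to $\Sigma$, the surface moves with the fluid, and $p=0$ on $\Gamma(t)$.

We parametrize $\Gamma(t)$ by particles $Z(t,\alpha)$, so that $Z_t=u(t,Z)$ and $Z-\alpha$ is $2\pi$-periodic. The Taylor coefficient is $a=-N\cdot\nabla p$, where $N$ is the outer normal. We mostly use
$$P=-\frac a{|Z_\alpha|}=-\frac{Z_\alpha\times(Z_{tt}+ig)}{|Z_\alpha|^2},\qquad\text{so that}\quad \nabla p(t,Z)=iPZ_\alpha . \tag{2}$$

### Previous results

The problem is locally well posed when $a>0$ [1–4]. Continuation criteria involve the regularity of the surface, the velocity gradient and the Taylor coefficient [4, 5]. It has been open whether the surface of a smooth, initially stable gravity wave can lose regularity without a collision; see the survey of Liu and Pego [6]. The closest results that we know are the following.

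* Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano [7], and Coutand and Shkoller [8], constructed splash and splat singularities. The surface touches itself but stays locally smooth. Luo and Yang [9] treat collapsing cavities. Zhou [10] gives an indirect breakdown argument in a container.
* Córdoba, Enciso and Grubic [11] proved singularity formation for waves that have angled crests initially.
* Carballeira, Castro-López, García-Juárez, Gómez-Serrano and Pasquariello [12] recently proved self-similar corner formation for *capillary* waves on an unbounded, asymptotically wedge-shaped domain. Surface tension drives that singularity.
* There are explicit singular solutions whose surface particles move ballistically, due to Zubarev, Karabut and others (see [6]). They never satisfy $a>0$.
* Su [13] proved that the Taylor sign can be lost in finite time in the presence of point vortices. Ill-posedness at particular states with $a<0$ is proved in [14, 15]. Energy transfer to high frequencies with constant vorticity is proved in [16].

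### New results

**Theorem 1.** *Assume one of the following:*

*(a) $b$ is not constant, and $g>0$ and $\omega\in\mathbb R$ are arbitrary;*

*(b) $b$ is constant, $\omega\ne0$, and $0<g<g_0(\omega)$.*

*Let $\varpi$ be any modulus of continuity. There are a smooth solution on a finite interval $[t_0,T)$ and an interval $I$ of particles with these properties.*

1. *The initial data are smooth, in fact of Gevrey class 2, and $a(t_0,\cdot)>0$.*
2. *Every smooth solution with the same data coincides with this one as long as both exist.*
3. *$\Gamma(t)$ is the graph of a function $\eta\in C([t_0,T];C^1)$ with $\min(\eta-b)>0$. The velocity and the Taylor coefficient are bounded.*
4. *For every subinterval $I'\subset I$, the suprema of $|\text{curvature}|$ and of $|\nabla u|$ over $Z(t,I')$ tend to $\infty$ as $t\uparrow T$.*
5. *On every such arc, the tangent angle at time $T$ is not Hölder continuous, and admits no multiple of $\varpi$ as a modulus of continuity. The surface velocity at time $T$ is in $C^{1/2}$, but not in $C^\theta(I')$ for any $\theta>1/2$.*

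*If $\omega=0$, the velocity has a periodic potential.*

By scaling, case (b) covers every $g>0$ and $\omega\neq0$ when the period is long enough.

Call a solution *analytic* if $Z$ is smooth in $t$ with values in the functions holomorphic on a fixed strip in $\alpha$. A *crossing* is an analytic solution near $t=0$, with $\operatorname{Re}Z_\alpha>0$, such that
$$\max_\alpha P(0,\alpha)=0,\qquad P_t(0,\alpha)>0\ \text{ wherever }P(0,\alpha)=0 .$$

**Theorem 2.** *Let $Z^0$ be a crossing and let $\tau>0$ be small. For every $\varepsilon>0$ and every $\varpi$ there is a solution on $[t_0,T)=[-\tau^2,\tau)$ with properties 1–5 and $\|Z-Z^0\|_{C^1_{t,\alpha}}\le\varepsilon$. If $\omega=0$, it has the same circulation as $Z^0$.*

Theorem 1 follows from Theorem 2 and the construction of crossings in Section 9.

Our solutions violate the Taylor condition on part of the surface during a short interval before $T$. This is why property 2 needs its own proof. Irrotational flow over a flat bottom or in infinite depth always has $a>0$, and is not covered. We do not claim that the blow-up is stable.

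### Method

The guiding idea comes from the work of Castro, Córdoba, Fefferman and Gancedo on the Muskat problem [17]. They carry an analytic solution through the Rayleigh–Taylor transition. They then perturb it on $[-\tau^2,\tau]$, inside a domain of analyticity that closes at the final time.

For water waves the growth rate at frequency $k$ is only $\sqrt k$, so one such domain cannot serve all frequencies. We add one wave packet at a time, and use a strip of width about $k^{-1/2}(T-t)$ for the packet of frequency $k$. In this shrinking strip the perturbation equations are parabolic, and the fastest growing frequencies are comparable to $k$.

The passage from linear to nonlinear growth follows the idea of Guo–Strauss [18] and Grenier [19]. The iteration over separated scales is in the spirit of Bourgain–Li [20] and Córdoba–Martínez-Zoroa [21]. Duchon and Robert [22] used Wiener algebras in a related way for vortex sheets.

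## 2. Boundary formulation

Call a curve $Z$ *admissible* if it lies strictly above $\Sigma$ and $\operatorname{Re}Z_\alpha>0$. Let $Z$ be smooth and admissible, and let $n$ be smooth and real. In the fluid there is a unique divergence-free and curl-free field $v$, tangent to $\Sigma$, with $v\cdot Z_\alpha=n$ on the surface. It is found by solving a mixed Dirichlet–Neumann problem for a potential with period $\int n$. Set
$$\mathcal T(Z)n=Z_\alpha\times v(Z),\qquad \mathcal V(Z)n=v(Z)=\frac{n+i\mathcal T(Z)n}{\overline{Z_\alpha}} .$$

Fix an analytic divergence-free field $u_*$ above $\Sigma$, tangent to $\Sigma$, with curl $\omega$. One may take the stream function $\omega y^2/2$ minus a bounded harmonic function. With $m=Z_t\cdot Z_\alpha$, the problem becomes
$$Z_t=U:=u_*(Z)+\mathcal V(Z)\big(m-u_*(Z)\cdot Z_\alpha\big),\qquad m_t=\partial_\alpha\big(\tfrac12|U|^2-g\operatorname{Im}Z\big). \tag{3}$$
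Indeed, the second equation says that the curl-free field $u_t+u\cdot\nabla u+ig$ is normal to the surface. Equivalently, it equals $-\nabla p$ for a periodic $p$ vanishing there.

### Norms

Write $D=-i\partial_\alpha$, $H=-i\operatorname{sgn}D$ and $e_\xi=e^{i\xi\alpha}$. For $0\le r\le1$, let $A_r^j$ be the Banach algebra with norm
$$\sum_{\xi\in\mathbb Z}(1+|\xi|)^je^{r|\xi|}|\hat f(\xi)|.$$
Put $A_r=A_r^0$, with norm $\|\cdot\|_r$. Define $A_r(\mathbb T^2)$ with the weight $e^{r(|\xi_1|+|\xi_2|)}$.

To measure concentration near $\alpha=0$, let $0<h\le1$ and set
$$\chi=e^{i\alpha}-1,\qquad \|f\|_X=\|f\|_r+h^{-1}\|\chi f\|_r,\qquad \Lambda=h^{-1}+|D|.$$
The following facts hold uniformly in $r$ and $h$.

First, $\|f_1f_2\|_X\le\|f_1\|_r\|f_2\|_X$, and conjugation is bounded on $X$.

Second, $\|\chi f\|_0$ is the total variation of $\hat f$, so it bounds $\sup|\hat f|$. The commutator $[H,\chi]f$ involves only $\hat f(0)$ and $\hat f(-1)$. Hence $H$ and the mean are bounded on $X$.

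Third, a Fourier multiplier with Lipschitz constant $O(h)$ commutes with $\chi$ up to an operator of norm $O(h)$ on $A_r$. Hence $h^{-1}\Lambda^{-1}$ is bounded on $X$, and
$$\|\Lambda f\|_X\simeq h^{-1}\|f\|_X+\|f_\alpha\|_X. \tag{4}$$

**Lemma 3.** *Let $Z$ range over a family of admissible curves such that the functions $Z-\alpha$ form a compact subset of $A_\rho$, $\rho>0$. There are $r_0>0$ and $C$ such that, for $0\le r\le r_0$ and $0<h\le1$:*

*(i) For $\|w\|_{A_r^1}<1/C$, the operators $\mathcal T(Z+w)$ and $\mathcal V(Z+w)$ are given by power series in $w$. Their $j$-linear terms have norm at most $C^{j+1}$ as maps from $(A^1_r)^j$ to operators on $A_r$, or on $X$.*

*(ii) $\mathcal T(Z)=H+\mathcal R$, where the kernel of $\mathcal R$ has norm at most $C$ in $A_{2r_0}(\mathbb T^2)$.*

*(iii) Along a smooth family of curves in the ball of (i), $\mathcal T-H$ has a smooth kernel that depends smoothly on the parameter.*

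*Proof.* Let $\phi$ map the region above $\Sigma$ conformally onto the upper half-plane, with $\phi(z+2\pi)=\phi(z)+2\pi$. Put $\zeta=\phi(Z)$. Then $\bar v=\phi'\,Q\circ\phi$, where $Q$ is holomorphic, periodic, and real on $\mathbb R$. Moreover
$$q:=Q(\zeta)\zeta_\alpha=n-i\mathcal Tn.$$
Schwarz reflection and the Cauchy–Plemelj formula give $q=\mathcal Cq$, where
$$\mathcal Cq=\frac{\zeta_\alpha(\alpha)}{2\pi i}\,\mathrm{p.v.}\!\int_{\mathbb T}\Big[q(\beta)\cot\frac{\zeta(\alpha)-\zeta(\beta)}2-\bar q(\beta)\cot\frac{\zeta(\alpha)-\bar\zeta(\beta)}2\Big]d\beta .$$
For real $\theta$ put $\mathcal K\theta=\operatorname{Im}\mathcal C(i\theta)$. Taking imaginary parts gives
$$(\mathrm{Id}-\mathcal K)\mathcal Tn=-\operatorname{Im}\mathcal Cn. \tag{5}$$

*Dependence on the curve.* Put $E=e^{i\zeta}$ and
$$d(\alpha,\beta)=\frac{E(\alpha)-E(\beta)}{e^{i\alpha}-e^{i\beta}} .$$
This function does not vanish. Summing finite geometric series gives $\|d\|_{A_r(\mathbb T^2)}\le e^r\|E\|_{A_r^1}$. We have
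$$\zeta_\alpha(\alpha)\cot\frac{\zeta(\alpha)-\zeta(\beta)}2=K(\alpha,\beta)\Big(\cot\frac{\alpha-\beta}2+i\Big),\qquad K=\frac{\zeta_\alpha(\alpha)(E(\alpha)+E(\beta))}{2e^{i\alpha}d},$$
and $K=1$ on the diagonal.

If $F$ is analytic near the range of an analytic function $f$, Cauchy's estimates give $\|F^{(j)}(f)/j!\|_{r_0}\le C^{j+1}$ for small $r_0$. By the algebra property, $K$ and the reflected kernel are therefore power series in $w\in A^1_r$ with values in $A_r(\mathbb T^2)$, uniformly in $r\le r_0$.

The operator with kernel $\frac1{2\pi}K\cot\frac{\alpha-\beta}2$ equals $\sum\hat K(j,l)\,e_jHe_l$. Its norm on $A_r$ or $X$ is at most $C\|K\|_{A_r(\mathbb T^2)}$. Regular kernels are treated in the same way, with the mean in place of $H$. So $\mathcal C$ has an expansion as in (i).

At $w=0$, the operator $\mathcal C+iH$ has analytic kernels. Hence $\mathcal K$ has an analytic kernel and is compact on $A_0$.

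*Invertibility.* Suppose $\theta=\mathcal K\theta$. Then $\theta$ is analytic. Set
$$F(z)=\frac1{4\pi}\int\theta(\beta)\Big[\cot\frac{z-\zeta(\beta)}2+\cot\frac{z-\bar\zeta(\beta)}2\Big]d\beta .$$
Its limits from above and below the curve satisfy $2\zeta_\alpha F_\pm=\mp i\theta+\mathcal C(i\theta)$. Thus $\zeta_\alpha F_+$ is real. Its integral is $2\pi F(i\infty)=-i\int\theta$, which must therefore vanish.

Above the curve, $F$ then has a bounded periodic primitive whose imaginary part is constant on the curve. So $F_+=0$ and $\zeta_\alpha F_-=i\theta$. Since $F$ is real on $\mathbb R$, it defines a field $v$ with $n=0$. Hence $\theta=0$.

By the Fredholm alternative, $\mathrm{Id}-\mathcal K$ is invertible on $A_0$, uniformly over the compact family. The identity
$$(\mathrm{Id}-\mathcal K)^{-1}=\mathrm{Id}+\mathcal K+\mathcal K(\mathrm{Id}-\mathcal K)^{-1}\mathcal K$$
shows that the inverse is the identity plus an operator with analytic kernel. With (5), this gives (ii). A Neumann series gives (i). The same identity with smooth kernels gives (iii). ∎

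Invariance under translation of $\alpha$ gives
$$\partial_\alpha[\mathcal T(Z)n]=\mathcal T(Z)n_\alpha+d\mathcal T(Z)[Z_\alpha]n, \tag{6}$$
and likewise for $\mathcal V$. In the ball of Lemma 3, the right side of (3) is thus a smooth map $A_r^{j+2}\times A_r^{j+1}\to A_r^j\times A_r^j$ for every integer $j\ge0$. In particular, a solution that is continuous in time with values in some $A_\rho$, $\rho>0$, is an analytic solution.

The right side of (3) is also locally Lipschitz from $A_r^1\times A_r$ to $A_{r'}^1\times A_{r'}$, with constant $C/(r-r')$. This is the hypothesis of the abstract Cauchy–Kovalevskaya theorem [23]. Analytic data therefore give an analytic solution for a short time in both directions.

## 3. The perturbation equations

In Sections 3–6 we fix times $t_0<t_1<T$, the interval $J=[t_0,T]$, a closed interval $I$ of particles, and a Lipschitz function $\lambda:J\to(0,1]$. We put
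$$\Theta(t)=\int_t^T\lambda,\qquad\text{and assume}\quad t_1-t_0\le\Theta(t_1)/100 .$$
We also fix an analytic solution $Z$ on $J$, with admissible surfaces, such that
$$P<\lambda^2\ \text{ on }J\times\mathbb T,\qquad |P|<1\ \text{ on }J\times I,\qquad P>(0.99\lambda)^2\ \text{ on }[t_1,T]\times I. \tag{H}$$
Choose any point of $I$, and translate labels so that it is $\alpha=0$.

Constants may depend on these objects, but not on the small parameters $h$ and $\delta$. Unless stated otherwise, norms at time $t$ use the radius
$$r(t)=h^2+\tfrac35h\,\Theta(t).$$

The function $\overline{u-u_*}$ is holomorphic and has analytic boundary values. Hence $u$, and then $p$, extend analytically across $\Gamma(t)$, smoothly in $t$, and (1) continues to hold. We look for a second solution of (3) in the form
$$Z'=Z+w,\qquad m'=u(t,Z')\cdot Z'_\alpha+n. \tag{7}$$
Its surface velocity is $U'=u(t,Z')+v$, where $v=\mathcal V(Z')n$. By (1),
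$$\partial_t[u(t,Z')]=-\nabla p-ig+(v\cdot\nabla)u.$$
Substituting in (3) gives
$$n_t=v\cdot U'_\alpha+\partial_\alpha[p(t,Z')]-Z'_\alpha\cdot(v\cdot\nabla)u.$$
Also $v\cdot(Z'_\alpha\cdot\nabla)u-Z'_\alpha\cdot(v\cdot\nabla)u=\omega Z'_\alpha\times v$. So (3) is equivalent to
$$\begin{aligned}w_t&=u(t,Z+w)-u(t,Z)+v,\qquad v=\mathcal V(Z+w)n,\\ n_t&=\partial_\alpha\big[p(t,Z+w)+\tfrac12|v|^2\big]+\omega\,\mathcal T(Z+w)n .\end{aligned} \tag{8}$$

Put $\nu=Z_\alpha\times w$ and $\sigma=Z_\alpha\cdot w$. Using (2), $Z_{\alpha t}=(Z_\alpha\cdot\nabla)u$ and $\operatorname{div}u=0$, we find that the linear part of (8) is
$$\nu_t=\mathcal Tn,\qquad \sigma_t=n+c_1\nu+c_2\sigma,\qquad n_t=\partial_\alpha(P\nu)+\omega\mathcal Tn. \tag{9}$$
Here $\mathcal T=\mathcal T(Z)$, and $c_1,c_2$ are smooth functions of $Z_\alpha$ and $\nabla u(t,Z)$, analytic in $\alpha$. The remainders in (8) are
$$\begin{aligned}F&=u(Z+w)-u(Z)-(w\cdot\nabla)u(Z)+(\mathcal V(Z+w)-\mathcal V(Z))n,\\ G&=\partial_\alpha\big[p(Z+w)-w\cdot\nabla p(Z)+\tfrac12|v|^2\big]+\omega(\mathcal T(Z+w)-\mathcal T(Z))n.\end{aligned}$$

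In the unknown $W=(\Lambda\nu,\Lambda\sigma,n/h)$, system (8) reads
$$hW_t=\mathcal LW+\mathcal N(W),\qquad \mathcal N=\big(h\Lambda(Z_\alpha\times F),\ h\Lambda(Z_\alpha\cdot F),\ G\big). \tag{10}$$
By Lemma 3(ii) and $\|\Lambda^{-1}\|\le h$, we have $\mathcal L=M(t,\alpha,D)+O(h)$ in the operator norm of $A_r$, where
$$M(t,\alpha,\xi)=\begin{pmatrix}0&0&-ih^2\xi\\0&0&h^2|\xi|\\ P(t,\alpha)\dfrac{i\xi}{h^{-1}+|\xi|}&0&0\end{pmatrix}.$$

Write $\|W\|_+=\|W\|_X+h^2\|W_\alpha\|_X$.

**Lemma 4.** *We have $\mathcal N(0)=0$. If $\|W\|_X,\|\tilde W\|_X\le c$, then*
$$\|\mathcal N(W)-\mathcal N(\tilde W)\|_X\lesssim(\|W\|_X+\|\tilde W\|_X)\|W-\tilde W\|_++(\|W\|_++\|\tilde W\|_+)\|W-\tilde W\|_X .$$

*Proof.* Let $x=\|W\|_X$ and $y=\|W\|_+\ge x$. By (4), in the norm of $X$,
$$w,\,n=O(hx),\qquad w_\alpha=O(x),\qquad w_{\alpha\alpha}=O(h^{-2}y),\qquad n_\alpha=O(h^{-1}y).$$
Lemma 3 and (6) then give
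$$v=O(hx),\quad v_\alpha=O(h^{-1}y),\quad F=O(hx^2),\quad F_\alpha=O(h^{-1}xy),\quad G=O(xy).$$
Hence $\|\mathcal N\|_X\lesssim\|F\|_X+h\|F_\alpha\|_X+\|G\|_X\lesssim xy$.

Each of $F,F_\alpha,G$ is a convergent series of multilinear terms of degree at least two. Each term contains at most one factor $w_{\alpha\alpha}$ or $n_\alpha$. Replacing one factor at a time gives the difference estimate. ∎

## 4. The linear estimate

Put $\varrho(t)=e^{5\Theta(t)/(8h)}$ and
$$[\![W]\!]=\sup_J\varrho\|W\|_X+h^{-1}\int_J\varrho\|W\|_+\,dt.$$

**Proposition 5.** *For small $h$, the problem $hW_t=\mathcal LW+f$, $W(t_0)=0$, has a solution with*
$$[\![W]\!]\le Ch^{-1}\int_J\varrho\|f\|_X\,dt .$$

*Proof.* In Steps 1–3 we prove the estimate with $\|\cdot\|_{r(t)}$ in place of $\|\cdot\|_X$.

*Step 1: conjugation.* Let $Y=e^{r(t)|D|}W$. Since $r=O(h)$, conjugating multiplication by $P$ changes it by an operator of norm at most $\sum|\hat P(j)|(e^{r|j|}-1)=O(h)$ on $A_0$. Thus
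$$hY_t=\big(M(t,\alpha,D)-\tfrac35\lambda(t)h^2|D|+O(h)\big)Y+e^{r|D|}f. \tag{11}$$

In this proof write $\eta=h^2|\xi|$ and $\tau=(t-s)/h$. Let $M_0$ be $M$ with its first column removed. Then $M_0^2=0$, and $M-M_0$ is a bounded operator. The propagator $S_0(t,s)$ of $M_0-\frac35\lambda h^2|D|$ is the multiplier
$$(\mathrm{Id}+\tau M_0)\exp\Big(-\frac{3\eta}{5h}\int_s^t\lambda\Big)=O(e^{-c\tau\eta}).$$
It is uniformly bounded, and summation over $\xi$ gives
$$h^{-1}\int_s^T\|h^2DS_0(t,s)Y\|_0\,dt\le C\|Y\|_0. \tag{12}$$
By Duhamel's formula, the full propagator $S(t,s)$ of (11) exists on $A_0$ and has norm at most $Ce^{C\tau}$.

*Step 2: the growth rate.* We claim that
$$\|S(t,s)\|\le C\exp\Big(\frac3{5h}\int_s^t\lambda\Big). \tag{13}$$
By (H) and continuity, $|\operatorname{Re}\sqrt{P(s,\alpha)}|\le\lambda(s)$ on a fixed complex strip in $\alpha$. On that strip,
$$M^3=\mu M,\qquad \mu=P\eta\,\frac{h|\xi|}{1+h|\xi|},\qquad |M|\le C(1+\eta),\qquad |M^2|\le C\eta.$$
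Therefore
$$e^{\tau M}=\mathrm{Id}+\frac{\sinh\tau\sqrt\mu}{\sqrt\mu}M+\frac{\cosh\tau\sqrt\mu-1}{\mu}M^2$$
has norm at most $C(1+\tau)(1+\tau\eta)e^{\tau\lambda(s)\sqrt\eta}$.

Let $E=\exp\big(\tau M(s,\alpha,\xi)-\frac35\tau\lambda(s)\eta\big)$. The inequality $\sqrt\eta\le(1+\eta)/2$ and Cauchy's estimates in $\alpha$ give
$$\|E\|_{A_0^1}\le C(1+\tau)e^{\tau\lambda(s)/2}e^{-c\tau\eta}. \tag{14}$$

Fix $\tau_0$, and insert $Ee_\xi$ into the homogeneous equation (11) for $0\le\tau\le\tau_0$. The symbol has Lipschitz constant $O(h)$ in $\xi$, so freezing the frequency produces an error at most $Ch\|E\|_{A_0^1}$. Freezing time produces an error at most $Ch\tau(1+\eta)\|E\|_{A_0^1}$. By (14), the total error is at most $C(\tau_0)h$ in $A_0$, uniformly in $\xi$.

The norm of an operator on $\ell^1$ is the supremum of the norms of its columns. So Duhamel's formula gives
$$\|S(s+h\tau_0,s)\|\le C(1+\tau_0)e^{\tau_0\lambda(s)/2}+C(\tau_0)h.$$
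Take $\tau_0$ large and then $h$ small. The right side is then at most $\exp\big(\frac3{5h}\int_s^{s+h\tau_0}\lambda\big)$. Iterating proves (13).

*Step 3: integration.* Since $5/8>3/5$, estimate (13) gives
$$\varrho(t)\|S(t,s)\|\le Ce^{-c(t-s)/h}\varrho(s).$$
This bounds $\sup\varrho\|Y\|_0+h^{-1}\int\varrho\|Y\|_0$ as required. To bound $h^{-1}\int\varrho\|h^2DY\|_0$, use Duhamel's formula relative to $S_0$, estimate (12), and the fact that $\varrho$ decreases.

*Step 4: localization.* The function $\chi W$ solves the same equation with forcing $\chi f+[\chi,\mathcal L]W$. The commutator has norm $O(h)$ on $A_r$. Apply the estimate just proved to $\chi W$, divide by $h$, and use the bound for $W$. ∎

## 5. A growing wave packet

Put $k=h^{-2}$, and put $\ell(t)=\sqrt{P(t,0)}$ for $t\ge t_1$.

**Proposition 6.** *For small $h$ there is a real $W^0=(\Lambda\nu^0,\Lambda\sigma^0,n^0/h)$, with $\int n^0\,d\alpha=0$, such that on $J$*
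$$\|W^0\|_+\le Ce^{-\Theta/(3h)},\qquad \|hW^0_t-\mathcal LW^0\|_X\le Ce^{-(1+\Theta(t_0))/h}.$$
*For $|\alpha|\le\pi h^2$,*
$$\nu^0_\alpha(T,\alpha)=\cos k\alpha+O(h),\qquad h^{-1}n^0(T,\alpha)=\ell(T)\cos k\alpha+O(h). \tag{15}$$

*Proof.* Define $\Phi(t)=\int_t^T\ell$ for $t\ge t_1$, and $\Phi(t)=\Phi(t_1)-(t_1-t)$ for $t\le t_1$. Our assumptions give
$$\Phi\ge\frac{0.98}{1.01}\,\Theta\ge\Big(\frac35+\frac13\Big)\Theta. \tag{16}$$

*Step 1: a local system.* In the equations for $\nu$ and $n$ in (9), replace $\mathcal T$ by $-i$ and let $\alpha$ range over $\mathbb R$. With $y=\alpha/h$, set
$$\nu=h^2e^{ik\alpha}f_1(t,y),\qquad n=ihe^{ik\alpha}f_2(t,y).$$
The system becomes
$$h\partial_tf_1=f_2,\qquad h\partial_tf_2=P(t,0)f_1+hB_hf,$$
where
$$B_hf=\frac{P(t,hy)-P(t,0)}hf_1-i\partial_y\big(P(t,hy)f_1\big)-i\omega f_2.$$
Prescribe $f(t_1,y)=e^{-\Phi(t_1)/h}e^{-y^2}(1,\ell(t_1))$.

Let $E_s$ be the space of holomorphic functions on $|\operatorname{Im}y|<s$ with norm $\sup e^{s|\operatorname{Re}y|}|f|$. Let $1\le s\le s'<s''\le2s$, and let $hs$ be small. Cauchy's estimate on discs of radius $\min(s''-s',1/s)$ gives
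$$\|B_hf\|_{E_{s'}}\le C_1\Big(\frac1{s''-s'}+s\Big)\|f\|_{E_{s''}},$$
with $C_1$ independent of $s$ and $h$.

Consider a Volterra operator on $J$ whose integrand obeys such a bound. Its $j$-th iterate maps $E_{2s}$ to $E_s$ with norm at most
$$\frac{\big(C_1|J|(j/s+s)\big)^j}{j!}.$$
These norms are summable if $s>eC_1|J|$. Fix $s\ge4(1+\Theta(t_0))$ so large that this holds for the two Volterra equations below.

*Step 2: solving the local system.* On $[t_0,t_1]$ we solve backward. Since $|P(t,0)|\le1$, the propagator for $e^{\Phi/h}f$ without the term $B_h$ has norm at most one. So the Volterra series converges, uniformly in $h$.

On $[t_1,T]$, put $f_\pm=\frac12e^{\Phi/h}(f_1\pm f_2/\ell)$. Then
$$\partial_tf_+=\beta_h,\qquad \partial_tf_-=-\frac{2\ell}hf_--\beta_h,$$
where
$$\beta_h=\frac{B_h\big(f_++f_-,\,\ell(f_+-f_-)\big)-\ell'(f_+-f_-)}{2\ell}.$$
The data are $(e^{-y^2},0)$. The free propagator again has norm at most one. We conclude that
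$$\|f(t)\|_{E_s}\le Ce^{-\Phi(t)/h}\qquad(t\in J). \tag{17}$$

Let $\gamma$ solve
$$2\ell\gamma_t=P_\alpha(t,0)\,y\gamma-i\ell^2\gamma_y-(i\omega\ell+\ell')\gamma,\qquad\gamma(t_1)=e^{-y^2}.$$
Substitution gives a solution of the form $\gamma=\exp(-y^2+\gamma_1(t)y+\gamma_0(t))$. In particular, $\gamma(T,0)\ne0$.

The pair $(\gamma,0)$ satisfies the integral equations for $(f_+,f_-)$ up to $O(h)$ in $E_{2s}$. For the first component this follows from Taylor's formula for $P(t,hy)$. For the second it follows by integrating the factor $\exp(-2h^{-1}\int\ell)$. The Volterra series gives
$$(f_+,f_-)=(\gamma,0)+O(h)\quad\text{in }E_s. \tag{18}$$
We now multiply $f$ by the constant $1/(i\gamma(T,0))$.

*Step 3: periodization.* Let $F_j$ be the $2\pi$-periodization of $e^{ik\alpha}f_j(t,\alpha/h)$. Its Fourier coefficients are $\frac h{2\pi}\hat f_j(\zeta)$, where $\zeta=h(\xi-k)$. By (17) and a contour shift,
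$$|\hat f_j(\zeta)|+|\partial_\zeta\hat f_j(\zeta)|\le Ce^{-\Phi/h}e^{-s|\zeta|}.$$
Also $r|\xi|\le1+\frac{3\Theta}{5h}+\frac s4|\zeta|$. By (16),
$$e^{r|\xi|}\Big(|\hat F_j(\xi)|+h^{-1}|\hat F_j(\xi)-\hat F_j(\xi-1)|\Big)\le Che^{-\Theta/(3h)}e^{-3s|\zeta|/4}.$$
Summing over $\xi$ gives $\|(h^2\partial_\alpha)^lF_j\|_X\le C_le^{-\Theta/(3h)}$ for each $l$.

The modes $\xi\le k/2$ have $|\zeta|\ge1/(2h)$. They contribute $O(e^{-s/(3h)})$, even after applying finitely many derivatives and powers of $h^{-1}$. Discard them. On the remaining modes $H=-i$, and $\mathcal R$ contributes $O(e^{-r_0k})$ by Lemma 3(ii).

Let $\nu^0$ and $n^0$ be the real parts of the truncated functions $h^2F_1$ and $ihF_2$. They satisfy their equations in (9) with the stated error, and (18) gives (15).

Finally, define $\sigma^0$ by its equation in (9), with $\sigma^0(t_0)=0$. Since $r$ decreases, Gronwall's inequality gives
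$$\sum_{l\le2}\|(h^2\partial_\alpha)^l\sigma^0(t)\|_X\le Ch\int_{t_0}^te^{-\Theta/(3h)}\le Ch^2e^{-\Theta(t)/(3h)}.$$
With (4), this completes the bound for $\|W^0\|_+$. ∎

## 6. One nonlinear step

Write $[f]=f(T,\pi h^2)-f(T,0)$.

**Proposition 7.** *There are $c,C>0$ with the following property. For all small $\delta>0$ and all $0<h\le\delta$, there is an analytic solution $Z'=Z+w$ on $J$ with*
$$\|w\|_{A^1_{r(t)}}+h^{-1}\|w_t\|_{r(t)}\le C\delta e^{-\Theta/(3h)}, \tag{19}$$
$$|P'-P|+(h+|\chi|)\,|P'_t-P_t|\le C\delta e^{-\Theta/(3h)}, \tag{20}$$
$$\big|[\arg Z'_\alpha]\big|\ge c\delta,\qquad \big|[Z'_t]\big|\ge c\delta h. \tag{21}$$
*Here $P'$ is the function (2) for $Z'$. If $\omega=0$, then $Z'$ and $Z$ have the same circulation.*

*Proof.* Put $W=\delta W^0+R$ in (10), with $R(t_0)=0$. Then
$$hR_t=\mathcal LR+\mathcal N(\delta W^0+R)-\delta(hW_t^0-\mathcal LW^0).$$
Since $2/3>5/8$,
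$$h^{-1}\int_J\varrho\,e^{-2\Theta/(3h)}\,dt\le C.$$
Let $\Psi(R)$ be the solution of the linear problem with the last two terms as forcing. Lemma 4 and Propositions 5 and 6 give
$$[\![\Psi(R)]\!]\le C(\delta+[\![R]\!])^2+C\delta h^{-1}e^{-1/h},$$
$$[\![\Psi(R)-\Psi(\tilde R)]\!]\le C(\delta+[\![R]\!]+[\![\tilde R]\!])\,[\![R-\tilde R]\!].$$
So $\Psi$ has a real fixed point with $[\![R]\!]\le C\delta^2$, and
$$\|W(t)\|_X\le C\delta e^{-\Theta/(3h)}.$$

This bound and (8) give (19). The solution is analytic because $r\ge h^2$. The circulation statement follows from (7) and $\int n(t_0)\,d\alpha=0$.

For (20), let $X_0$ denote $X$ with radius zero. We claim that
$$\|\partial_t^i\partial_\alpha^jw_\alpha\|_{X_0}+h^{-1}\|\partial_t^i\partial_\alpha^j(n,w_t)\|_{X_0}\le C_{ij}\,h^{-i-2j}\,\delta e^{-\Theta/(3h)}.$$
For $i=0$ this follows from $r\ge h^2$ and (8). Suppose it holds up to order $i$, for all $j$. Then:

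* the bound of order $i+1$ for $w_\alpha$ is the bound of order $i$ for $\partial_\alpha w_t$;
* the bound for $n$ follows by differentiating the second equation of (8), using Lemma 3, (6) and Leibniz' rule;
* the bound for $w_t$ then follows in the same way from the first equation.

This proves the claim. In particular, $w_\alpha$, $w_{tt}$, $hw_{\alpha t}$ and $hw_{ttt}$ are $O(\delta e^{-\Theta/(3h)})$ in $X_0$. Since $(h+|\chi|)|f|\le h\|f\|_{X_0}$, formula (2) gives (20).

For $t=T$ and $|\alpha|\le\pi h^2$, formula (15) and the bound on $R$ give
$$\nu_\alpha=\delta\cos k\alpha+O(\delta^2),\qquad n=h\delta\,\ell(T)\cos k\alpha+O(h\delta^2).$$
Moreover,
$$\arg Z'_\alpha=\arg Z_\alpha+\frac{\nu_\alpha}{|Z_\alpha|^2}+O(\delta^2),\qquad[\arg Z_\alpha]=O(h^2).$$
This gives the first inequality in (21).

Next, $n=v\cdot Z'_\alpha$, with $v=O(h\delta)$ and $[Z'_\alpha]=O(\delta)$. Hence $|[v]|\ge ch\delta$. Since $[Z'_t-v]=[u(T,Z')]=O(h^2)$, the second inequality follows when $h\le c'\delta$.

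It remains to treat $c'\delta<h\le\delta$. In that range run the same construction with $\delta/c'$ in place of $\delta$, which only changes the constants. ∎

## 7. Blow-up

We now prove Theorem 2, except for uniqueness.

**The time interval.** Let $Z^0$ be a crossing, with function $P^0$. Let $\gamma_*>0$ be the maximum of $P^0_t(0,\cdot)$ on the zero set of $P^0(0,\cdot)$, attained at $\alpha_*$.

Near this zero set, and for small $|t|$, we have $0<P^0_t\le1.001\gamma_*$. Away from it, $P^0<0$. So $P^0<0$ for small $t<0$, while for small $t>0$,
$$P^0(t,\cdot)\le1.001\gamma_*t,\qquad P^0(t,\alpha_*)\ge0.999\gamma_*t.$$
Set
$$t_0=-\tau^2,\qquad t_1=\tau^2,\qquad T=\tau,\qquad \lambda(t)=\sqrt{1.002\,\gamma_*\max(t,t_1)}.$$
Since $\Theta(t_1)\simeq\tau^{3/2}$, the assumptions of Section 3 hold for small $\tau$ and a small interval $I$ around $\alpha_*$. Also $P^0(t_0,\cdot)<0$, and $P^0_t>0$ on $\{P^0=0\}$.

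By compactness, there is $c_0>0$ with two properties:

* Every continuous $P$ with $|P-P^0|\le c_0$ satisfies (H) and $P(t_0,\cdot)<0$.
* We have $P^0_t>c_0$ on the set $\mathcal Z=\{|P^0|\le c_0\}\subset J\times\mathbb T$.

The first property implies that $\mathcal Z$ does not meet $[t_1,T]\times I$.

**The iteration.** Choose a dense sequence of points $\alpha_j$ in the interior of $I$. Given $Z^{j-1}$, apply Proposition 7 at $\alpha_j$ to obtain $Z^j=Z^{j-1}+w^j$. Let $\delta_j,h_j$ be its parameters and $r_j$ its radius. Let $d_j$ be the number $c\delta_j$ in (21).

On $\mathcal Z\cap\{t\ge t_1\}$, the function $|\chi(\alpha-\alpha_j)|$ is bounded below. For $t\le t_1$, the factor $h^{-1}e^{-\Theta/(3h)}$ is bounded uniformly in $h$. So (20) controls $P^j_t-P_t^{j-1}$ on $\mathcal Z$, uniformly in $h_j$.

Fix a small $\varepsilon_0\le c_0$, and put
$$\varepsilon_j=2^{-j}\varepsilon_0\min(1,d_1,\dots,d_{j-1}).$$
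First choose $\delta_j$ so small that, for every $h_j\le\delta_j$,
$$\|w^j\|_{A^1_{r_j}}+h_j^{-1}\|w_t^j\|_{r_j}\le\varepsilon_je^{-\Theta/(3h_j)},\qquad \sup|P^j-P^{j-1}|+\sup_{\mathcal Z}|P_t^j-P_t^{j-1}|\le\varepsilon_j. \tag{22}$$
Then choose $h_j$ so small that
$$d_j\ge j\big(\varpi(h_j)+h_j^{1/j}\big). \tag{23}$$
By (22), condition (H) persists, so the induction continues.

**The limit.** We have $r_j\ge h_j^2$ and $|\xi|^{1/2}\le h_j^{-1}e^{h_j^2|\xi|}$. Hence (22) gives
$$Z^j-\alpha\to Z-\alpha\ \text{ in }C(J;A_0^1),\qquad Z^j_t\to Z_t\ \text{ in }C(J;A_0^{1/2}).$$
For small $\varepsilon_0$, all these curves are admissible, lie in the ball of Lemma 3 around $Z^0$ with $r=0$, and are $\varepsilon$-close to $Z^0$.

The arithmetic-geometric mean inequality gives
$$\frac{\Theta}{3h_j}+\frac35h_j\Theta|\xi|\ge\frac12\Theta|\xi|^{1/2}.$$
So $\sum w^j$ and $\sum w^j_t$ also converge with the Fourier weight $e^{\Theta(t)|\xi|^{1/2}/2}$. Thus the limit is of Gevrey class 2 for $t<T$.

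By Lemma 3, (6) and (3), the convergence holds in $C^\infty$ on compact subintervals of $[t_0,T)$. The limit solves (3). Elliptic regularity gives a solution $(u,p)$ that is smooth up to the boundary.

The functions $P^j$ converge uniformly. The maximum principle for $\overline{u-u_*}$ bounds $u$. This proves properties 1 and 3. By (22) and the choice of $c_0$, we also have
$$P_t>0\quad\text{on }\{P=0\},\qquad t_0\le t<T. \tag{24}$$

**The singularity.** Consider increments at time $T$ between $\alpha_j$ and $\alpha_j+\pi h_j^2$. All later steps together change the increment of the tangent angle by at most $C\varepsilon_0d_j$. They change the increment of the velocity by at most $C\varepsilon_0d_jh_j$, because $A_0^{1/2}\subset C^{1/2}$. Here $C$ depends only on $Z^0$.

For small $\varepsilon_0$, the two increments in the limit are therefore at least $d_j/2$ and $d_jh_j/2$. Every subinterval of $I$ contains infinitely many of these pairs of points. So (23) gives property 5.

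Suppose the curvature stayed bounded on $I'$ along a sequence $t\uparrow T$. The tangent angles converge uniformly, so the final angle would be Lipschitz on $I'$. This contradicts property 5. The same argument applies to $\nabla u$, because $Z_{t\alpha}=(Z_\alpha\cdot\nabla)u$. This proves property 4.

## 8. Uniqueness among smooth solutions

Let $(Z',m')$ be another smooth solution with the same data and labels. Suppose the two solutions agree up to a time before $T$, which we translate to $0$. It suffices to show that they agree a little longer. By (3), the difference $(w,\tilde m)=(Z'-Z,m'-m)$ vanishes to infinite order at $t=0$. In this section $\|\cdot\|$ denotes the $L^2$ norm.

**Reduction to a differential inequality.** Define $\nu$ and $\sigma$ as before, and put
$$n=\tilde m-Z_t\cdot w_\alpha-Z_\alpha\cdot(w\cdot\nabla)u .$$
This is the linearization of (7). At an analytic solution, it transforms the linearization of (3) into (9).

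That operator identity passes to our solution, which is a $C^\infty$ limit of analytic ones. Here we use that $\nabla u$ on the surface is determined by $Z_\alpha$, $Z_{t\alpha}$ and $\omega$.

By Taylor's formula, $(\nu,\sigma,n)$ therefore satisfies (9) up to an error $Q$ such that, for some fixed $l$,
$$\|Q\|+\|Q_t\|\lesssim\|(w,\tilde m)\|_{H^l}^2\le\|(w,\tilde m)\|_{H^{-1}}\|(w,\tilde m)\|_{H^{2l+1}}=o(1)\,(\|w\|+\|n\|)$$
as $t\downarrow0$. Put
$$Y=\big(\sigma,(1+|D|)^{-1}n\big),\qquad \mathcal E=\|\nu\|+\|\nu_t\|+\|Y\|,\qquad B=|D|^{1/2}P|D|^{1/2}.$$

By Lemma 3(iii), $\mathcal T-H$ is smoothing. So the first equation of (9) gives $\|n\|\lesssim\mathcal E$ for small $t$. Differentiate that equation in time, and use that $|D|P-B$ is bounded on $L^2$. With the other two equations, we obtain
$$\|\nu_{tt}-B\nu\|+\|Y_t\|\le C\mathcal E. \tag{25}$$

**A Carleman estimate.** By (24) and compactness, $P_t\ge-C_0P^2$ near $t=0$. Let $\psi=-t+Kt^2/2$ on an interval $[0,2t']$ so short that $-1\le\psi'\le-\frac12$.

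Let $f$ be smooth and vanish to infinite order at both endpoints. Put $V=e^{s\psi}f$. Then
$$e^{s\psi}(f_{tt}-Bf)=\mathcal SV+\mathcal AV,\qquad \mathcal S=\partial_t^2+s^2\psi'^2-B,\qquad \mathcal A=-2s\psi'\partial_t-sK.$$
Through (26), norms and inner products are over space and time. Integration by parts gives
$$2(\mathcal SV,\mathcal AV)=4sK\|V_t\|^2+4s^3K\|\psi'V\|^2+2s\big(|\psi'|P_t|D|^{1/2}V,|D|^{1/2}V\big).$$
The commutator $[P,|D|^{1/2}]$ has order $-1/2$. So the last term is at least
$$-2sC_0(BV,|\psi'|PV)-Cs\|V\|^2.$$

Substitute $BV=V_{tt}+s^2\psi'^2V-\mathcal SV$, and integrate by parts in time. For $s\ge1+K$, this expression is at least
$$-C\big(s\|V_t\|^2+s^3\|V\|^2\big)-\|\mathcal SV\|^2,$$
with $C$ independent of $K$. Choose $K$ large. Since $\|\mathcal SV+\mathcal AV\|^2\ge\|\mathcal SV\|^2+2(\mathcal SV,\mathcal AV)$, we obtain
$$s\big(\|e^{s\psi}f\|^2+\|e^{s\psi}f_t\|^2\big)\le C\|e^{s\psi}(f_{tt}-Bf)\|^2. \tag{26}$$
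A single integration by parts also gives $s\|e^{s\psi}f\|\le2\|e^{s\psi}f_t\|$.

Multiply $\nu$ and $Y$ by a time cutoff that equals one on $[0,t']$ and vanishes near $2t'$. Apply (26) to the first product and the last inequality to the second. By (25),
$$s\int_0^{t'}e^{2s\psi}\mathcal E^2\,dt\le C\int_0^{t'}e^{2s\psi}\mathcal E^2\,dt+Ce^{2s\psi(t')}.$$
Since $\psi$ decreases, letting $s\to\infty$ gives $\mathcal E=0$ on $[0,t']$. This proves property 2 and completes the proof of Theorem 2. ∎

## 9. Existence of crossings

It suffices to find analytic data depending continuously on $\vartheta\in[\vartheta_-,\vartheta_+]$ such that, at $t=0$,
$$\min a>0\ \text{ for }\vartheta_-,\qquad \min a<0\ \text{ for }\vartheta_+,\qquad \dot a<0\ \text{ wherever }a=0. \tag{27}$$
Here $\dot a$ is the derivative along particles. An intermediate value of $\vartheta$ then gives a crossing. By compactness, (27) survives uniformly small changes of $(a,\dot a)$.

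### (a) A thin layer over a non-flat bottom

Let $s$ be arclength on $\Sigma$. Let $\mathbf t$ be the unit tangent and $\mathbf n$ the upward normal, with $\mathbf t_s=\kappa\mathbf n$.

Let $U(s)$ be real and analytic. Holomorphic continuation gives a divergence-free field $u$ near $\Sigma$, with curl $\omega$, that equals $U\mathbf t$ on $\Sigma$. Take it as initial velocity in the layer $\{0<\operatorname{Im}\phi<d\}$. For small $d$, the top of this layer is an analytic graph.

We claim that at $t=0$,
$$a=G+O(d),\qquad \dot a=\dot G+O(d), \tag{28}$$
where
$$G=g\,\mathbf n_2+\kappa U^2,\qquad \dot G=UG_s-2\kappa U(UU_s+g\,\mathbf t_2).$$

Consider first the flat problem $\Delta q=f$ in $0<y<d$, with $q=q_0$ on top and $q_y=q_1$ on the bottom. The maximum principle gives
$$|q|\le\|q_0\|_\infty+d\|q_1\|_\infty+d^2\|f\|_\infty.$$
Apply this to tangential derivatives, and recover normal derivatives from the equation and the bottom condition. It follows that data bounded in every $C^j$ give solutions bounded in every $C^j$, uniformly as $d\to0$.

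Using the coordinate $\phi$, apply this first to
$$-\Delta p=\operatorname{tr}(\nabla u)^2,\qquad p|_\Gamma=0,\qquad -\partial_{\mathbf n}p|_\Sigma=G.$$
This bounds $p$, and hence $u_t$. Then apply it to
$$-\Delta p_t=2\operatorname{tr}(\nabla u\nabla u_t),\qquad p_t|_\Gamma=-u\cdot\nabla p,\qquad -\partial_{\mathbf n}p_t|_\Sigma=2\kappa U\,(u_t\cdot\mathbf t).$$
Thus the values of $p$, $p_t$ and their derivatives on the two boundaries differ by $O(d)$.

In particular, $p_s=O(d)$ on $\Sigma$, so $u_t\cdot\mathbf t=-UU_s-g\,\mathbf t_2+O(d)$ there. Since $\nabla p$ is normal to $\Gamma$,
$$\dot a=-N\cdot\big(\nabla p_t+(u\cdot\nabla)\nabla p\big)=2\kappa U\,(u_t\cdot\mathbf t)+UG_s+O(d).$$
This proves (28).

Since $b$ is periodic and not constant, $\kappa$ takes both signs. On a maximal interval where $\kappa<0$, the function
$$L=\frac{\mathbf n_2}{2|\kappa|}+b$$
tends to infinity at the endpoints. Choose $s_0$ in this interval with $L_s(s_0)\ne0$.

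Let $0\le\beta\le1$ be a smooth bump supported in the interval and equal to one only at $s_0$. Put
$$U=\pm\beta\sqrt{g\,\mathbf n_2/|\kappa|}.$$
Then $G=g\,\mathbf n_2(1-\beta^2)$ vanishes only at $s_0$, and
$$\dot G(s_0)=-2g\,(\kappa UL_s)(s_0).$$
Choose the sign of $U$ to make this negative. Add to $U$ a bump supported in $\{\kappa>0\}$ so that $\int U\,ds=0$. This creates no new zero of $G$.

For the family $\vartheta U$, with $\vartheta$ in a small interval around $1$, the pair $(G,\dot G)$ satisfies (27). Replace $U$ by a $C^1$-close analytic function with zero mean, and then take $d$ small. By (28), the pair $(a,\dot a)$ satisfies (27).

When $\omega=0$, the circulation is $\vartheta\int U\,ds=0$, so the potential is periodic.

### (b) A flat bottom with nonzero vorticity

Take $b=-1$ and $u_*=(-\omega y,0)$. Use the data $Z=\alpha$ and $m=\epsilon n_0$, where $n_0$ is a trigonometric polynomial. On this surface $\mathcal T=-i\tanh D$.

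By (3), the time derivatives of $Z$ at $t=0$ are smooth functions of $(\epsilon,g)$ that vanish for $\epsilon=0$. At $g=0$, their first variations in $\epsilon$ are given by (9) with $P=0$:
$$\nu_t=\mathcal Tn,\qquad n_t=\omega\mathcal Tn.$$
Put $q=\omega\mathcal T^2n_0$ and $\epsilon=\vartheta g$. By (2), at $t=0$,
$$a/g=1+\vartheta q+O(g),\qquad \dot a/g=\vartheta\,\omega\mathcal Tq+O(g).$$

Since $\omega\ne0$, we can choose $n_0$ so that
$$q=-\cos\alpha+c(\sin2\alpha-2\sin\alpha),\qquad c=-\tfrac14\operatorname{sgn}\omega.$$
Then $1+q=(1-\cos\alpha)(1-2c\sin\alpha)$ is nonnegative and vanishes only at $\alpha=0$. At that point,
$$\omega\mathcal Tq(0)=\omega c\,(2\tanh1-\tanh2)<0.$$
So (27) holds for $\vartheta$ in a small interval around $1$ and all small $g>0$. This completes the proof of Theorem 1. ∎

## References

1. S. Wu, *Well-posedness in Sobolev spaces of the full water wave problem in 2-D*, Invent. Math. 130 (1997).
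2. D. Lannes, *Well-posedness of the water-waves equations*, J. Amer. Math. Soc. 18 (2005).
3. T. Alazard, N. Burq, C. Zuily, *On the Cauchy problem for gravity water waves*, Invent. Math. 198 (2014).
4. M. Ifrim, B. Pineau, D. Tataru, M. A. Taylor, *Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations*, arXiv:2309.05625.
5. C. Wang, Z. Zhang, W. Zhao, Y. Zheng, *Local well-posedness and break-down criterion of the incompressible Euler equations with free boundary*, arXiv:1507.02478.
6. J.-G. Liu, R. L. Pego, *In search of local singularities in ideal potential flows with free surface*, arXiv:2108.00445.
7. A. Castro, D. Córdoba, C. Fefferman, F. Gancedo, J. Gómez-Serrano, *Finite time singularities for the free boundary incompressible Euler equations*, Ann. of Math. 178 (2013).
8. D. Coutand, S. Shkoller, *On the finite-time splash and splat singularities for the 3-D free-surface Euler equations*, Comm. Math. Phys. 325 (2014).
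9. T. Luo, S. Yang, *Cavity collapse and vorticity gradient blow-up in free-boundary Euler flow*, arXiv:2611.16868; see also arXiv:2610.23605.
10. Y. Zhou, *Formulation of finite-time singularity for free-surface Euler equations*, arXiv:1211.4299.
11. D. Córdoba, A. Enciso, N. Grubic, *Finite-time singularity formation for angled-crested water waves*, arXiv:2303.00027.
12. A. Carballeira, G. Castro-López, E. García-Juárez, J. Gómez-Serrano, M. Pasquariello, *Self-similar solutions for capillary water waves*, arXiv:2611.31192.
13. Q. Su, *On the transition of the Rayleigh-Taylor instability in 2d water waves*, arXiv:2007.13849.
14. D. Ebin, *The equations of motion of a perfect fluid with free boundary are not well posed*, Comm. Partial Differential Equations 12 (1987).
15. C. Hao, *Rayleigh–Taylor instability and Hadamard ill-posedness for the rotating free-boundary Euler equations in three dimensions*, arXiv:2611.15083.
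16. B. Langella, A. Maspero, F. Murgante, S. Terracina, *Transfer of energy for pure-gravity water waves with constant vorticity*, arXiv:2604.08343.
17. A. Castro, D. Córdoba, C. Fefferman, F. Gancedo, *Breakdown of smoothness for the Muskat problem*, Arch. Ration. Mech. Anal. 208 (2013); arXiv:1201.2525.
18. Y. Guo, W. Strauss, *Instability of periodic BGK equilibria*, Comm. Pure Appl. Math. 48 (1995).
19. E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).
20. J. Bourgain, D. Li, *Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces*, Invent. Math. 201 (2015).
21. D. Córdoba, L. Martínez-Zoroa, *Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,1/2-\epsilon}\cap L^2$ force*, preprint (2023).
22. J. Duchon, R. Robert, *Global vortex sheet solutions of Euler equations in the plane*, J. Differential Equations 73 (1988).
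23. T. Nishida, *A note on a theorem of Nirenberg*, J. Differential Geom. 12 (1977).
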